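\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\hj}{\hat\jmath}
\newcommand{\tj}{\tilde\jmath}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Vortex motion for the dissipative Gross--Pitaevskii equation]{Vortex motion for the dissipative Gross--Pitaevskii equation in three and higher dimensions}
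\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the law of motion of the vortices of
$(1+i\beta_\eps)\partial_tu=\Delta u+\eps^{-2}(1-|u|^2)u$
as $\eps\to0$, in every dimension $N\geq3$, for $\beta_\eps=O(|\log\eps|)$ and arbitrary data of energy $O(|\log\eps|)$. The limit is a rectifiable flow of codimension two in the sense of Brakke, valid through singularities. Its velocity is the mean curvature if $\beta_\eps=o(|\log\eps|)$, and has an additional binormal component if $\beta_\eps$ is of order $|\log\eps|$.

\bigskip
\noindent CLASSIFICATION CODE: 35Q56, 35B25, 53E10.
\end{abstract}

\maketitle

\section{Introduction}

The dissipative Gross--Pitaevskii equation, also called the complex or mixed Ginzburg--Landau flow, reads
\begin{equation}\label{GP}
(1+i\beta_\eps)\partial_tu=\Delta u+\eps^{-2}(1-|u|^2)u.
\end{equation}
The unknown $u$ is a complex function of $x\in\T^N=\R^N/\mathbb Z^N$ and $t\geq0$. The small parameter $\eps$ is the size of a vortex core, and $\beta_\eps\in\R$ is the ratio of dispersion to damping. For $\beta_\eps=0$, \eqref{GP} is the parabolic Ginzburg--Landau equation, while the Gross--Pitaevskii equation corresponds, after rescaling time, to $\beta_\eps=\infty$. The flow dissipates the energy with density
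\[
e(u)=\tfrac12|\nabla u|^2+W(u),\qquad W(u)=\frac{(1-|u|^2)^2}{4\eps^2}.
\]
Vortices have codimension two. A vortex of degree one carries the energy $\pi L$ per unit area to leading order, where
\[
L=|\log\eps|.
\]
If $\beta_\eps/L\to\beta$, its normal velocity $V$ and mean curvature vector $H$ are expected to satisfy
\begin{equation}\label{formal}
V+\beta V^\perp=H,
\end{equation}
where $\perp$ is the rotation by a right angle in the normal plane. For $N=3$ this is the local induction law with friction that is used to model superfluid filaments \cite{Sch}.

The parabolic case is well understood. Jerrard and Soner \cite{JS99} and Lin \cite{Lin} obtained motion by mean curvature for well-prepared data, as long as the limit flow is smooth. Ambrosio and Soner \cite{AS} obtained a flow in the sense of Brakke \cite{Bra}, assuming a lower bound on the density. After work of Lin and Rivi\`ere \cite{LR} for $N=3$ and of Wang \cite{W04} for $N=4$, Bethuel, Orlandi and Smets \cite{BOS} proved convergence to a Brakke flow for all $N\geq3$ and all data of energy $O(L)$.

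For the mixed flow with $\beta_\eps\sim L$, the motion of point vortices in the plane was derived by Kurzke, Melcher, Moser and Spirn \cite{KMMS} and by Miot \cite{Mio}. For the undamped equation in higher dimensions, partial results are due to Jerrard \cite{Jer}. We are not aware of an analogue of \cite{BOS} for $N\geq3$ in the presence of dispersion, even for a fixed $\beta_\eps\neq0$. The parabolic theory rests on the maximum principle and on the monotonicity of the energy weighted by the backward heat kernel, and dispersion destroys both.

In this paper we establish the motion law in the whole range $\beta_\eps=O(L)$. For $a,b\in\mathbb C$ we write $a\cdot b=\operatorname{Re}(\bar ab)$ and $a\times b=\operatorname{Im}(\bar ab)$.

\begin{Theorem}\label{thm}
Let $N\geq3$, $M,T>0$ and $\beta_\eps/L\to\beta\in\R$. Let $u_\eps$ be solutions of \eqref{GP} on $[0,T]$ with $\int_{\T^N}e(u_\eps(0))\,dx\leq ML$. Along a subsequence $\eps\to0$, the following holds on $\T^N\times(0,T)$.
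\begin{enumerate}[(a)]
\item In the sense of measures,
\[
L^{-1}e(u_\eps)\,dx\,dt\rightharpoonup\tfrac12|w|^2\,dx\,dt+\nu_t\,dt,
\]
where $w$ is a smooth curl free vector field with $\partial_tw=\Delta w$.
\item For a.e.\ $t$, $\nu_t=\theta\,\cH^{N-2}\res\Sigma_t$, where $\theta>0$ and $\Sigma_t$ is a rectifiable set of finite $\cH^{N-2}$ measure. These varifolds have generalized mean curvature $H\in L^2(\nu_t\,dt)$.
\item The Jacobians $(\partial_iu_\eps\times\partial_ku_\eps)_{i,k=1}^N$ converge in distributions to $J_t\,dt$, with
\[
J_t=\pi q\;\xi^1\wedge\xi^2\;\cH^{N-2}\res\Sigma_t.
\]
Here $\xi^1,\xi^2$ is an orthonormal basis of the normal plane, and $q$ is an integer valued function with $0\leq\pi q\leq\theta$.
\item Let $\perp$ be the rotation of the normal plane that takes $\xi^1$ to $\xi^2$. There is a normal field $V\in L^2(\nu_t\,dt)$ such that
\begin{equation}\label{law}
V+\beta\,\frac{\pi q}{\theta}\,V^\perp=H.
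\end{equation}
The two-form $J_t$ is transported by $V$, that is, $\partial_tJ_t+d(\iota_VJ_t)=0$. Moreover, for all nonnegative $\varphi\in C_c^1(\T^N\times(0,T))$,
\begin{equation}\label{brakke}
\int_0^T\!\!\int\big(\partial_t\varphi+V\cdot\nabla\varphi-\varphi\,V\cdot H\big)\,d\nu_t\,dt\geq0.
\end{equation}
\end{enumerate}
\end{Theorem}

\begin{Remark}
Where $\theta=\pi q$, the law \eqref{law} is \eqref{formal}. This equality is not to be expected for general data, since a radial vortex of degree $q$ has energy density $\pi q^2$. The factor $\pi q/\theta$ appears because the Magnus force is proportional to the circulation, whereas tension and friction are proportional to the energy.
\end{Remark}

The law can be put in the following more explicit forms.

\begin{Theorem}\label{thm2}
The limit in Theorem \ref{thm} has these properties.
\begin{enumerate}
\item If $\beta_\eps=o(L)$, in particular if $\beta_\eps$ is constant, then $V=H$, and \eqref{brakke} is Brakke's inequality for mean curvature flow.
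\item With $b=\beta\pi q/\theta$, we have $V=(H-bH^\perp)/(1+b^2)$. For a.e.\ $t_1<t_2$,
\[
\nu_{t_2}(\T^N)+\frac1{1+\beta^2}\int_{t_1}^{t_2}\!\!\int|H|^2\,d\nu_t\,dt\leq\nu_{t_1}(\T^N).
\]
\item Let $N=3$. Suppose that in an open set $\Sigma_t$ is a smooth curve with $\theta=\pi$ and $q=1$, oriented by the vector product of $\xi^1$ and $\xi^2$. If $\kappa,\mathbf n,\mathbf b$ are its curvature, normal and binormal, then
\[
V=\frac{\kappa}{1+\beta^2}\,(\mathbf n-\beta\,\mathbf b).
\]
\end{enumerate}
\end{Theorem}

\begin{Remark}
For $\beta_\eps=0$ we recover the splitting of the energy and the motion law of \cite{BOS} at almost every time. We do not prove the pointwise estimates away from the vortices that are also obtained there. The range $|\beta_\eps|\gg L$, which contains the Gross--Pitaevskii equation, is not covered.
\end{Remark}

The proof attaches to each point the largest scale at which the scaled dissipation exceeds a threshold. Above that scale the energy is almost monotone. The points at which the threshold is reached may contain vortices, but their total energy is a small multiple of the dissipation, so they can be discarded. At the remaining points the vortices act through only $O(\log L)$ dyadic scales, and each scale contributes a bounded amount.

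Cutting at a scale that depends on the solution, and then paying for the number of dyadic blocks, is a device used for the Navier--Stokes equations by Cheskidov and Shvydkoy \cite{CS} and by Cheskidov and Dai \cite{CD}. Elliptic monotonicity on time slices was used for the Landau--Lifshitz equation in dimensions three and four by Melcher \cite{Mel} and Wang \cite{W06}. Lemmas \ref{le-harm} and \ref{le-eta} adapt the $\eta$-ellipticity argument of Bethuel, Brezis and Orlandi \cite{BBO} (see also \cite{Riv}) to a right-hand side that is only in $L^2$. The passage to the limit follows \cite{AS,BOS}, and the tangency argument at its end is as in Mugnai and R\"oger \cite{MR}.

Section \ref{sec:pre} fixes the notation, quotes three known results, and defines solutions. Both theorems are proved in Section \ref{sec:law}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
The relation $A\lesssim B$ means $A\leq CB$, where $C$ depends only on $N,M,T$ and $\sup|\beta_\eps|/L$. We always take $\eps$ small. The letter $\gamma$ denotes a positive exponent that may decrease from line to line, so that $\eps^\gamma$ absorbs powers of $L$. Indices $i,k$ run from $1$ to $N$, $\partial_0=\partial_t$, and repeated indices are summed. For $z=(x,t)$ we set $Q(z,r)=B(x,r)\times(t-r^2,t+r^2)$. These cylinders are the balls of a metric, so Vitali's covering lemma applies to them. For a map $u$ let
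\[
\tau(u)=\Delta u+\eps^{-2}(1-|u|^2)u,\qquad j(u)=u\times\nabla u,\qquad \omega=u/|u|,
\]
with $\omega=1$ where $u=0$. If $\int e(u)\leq ML$, then
\begin{equation}\label{omega}
\|u-\omega\|_2\lesssim\eps L^{1/2},\qquad \|j(u)-\omega\times\nabla u\|_1\lesssim\eps L.
\end{equation}

\subsection{Jacobians and varifolds}

\begin{Lemma}[{\cite[Theorem 2.1]{JS}}]\label{le-JS}
Let $\varphi$ be a Lipschitz function supported in a unit square of $\R^2$, let $u$ be of class $H^1$ near its support, and let $m=L^{-1}\int_{\operatorname{spt}\varphi}e(u)$. Then
\[
\Big|\int\varphi\,\partial_1u\times\partial_2u\Big|\lesssim\|\varphi\|_\infty\,m+\eps^\gamma\|\varphi\|_{W^{1,\infty}}(1+m).
\]
\end{Lemma}

\begin{Lemma}[\cite{JS,ABO,SS}]\label{le-comp}
Let $O\subset\R^n$ be open and $\int_Oe(u_\eps)\lesssim L$. Along a subsequence, the matrices $(\partial_au_\eps\times\partial_bu_\eps)$ converge in distributions to a finite measure
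\[
J=\pi q\;\zeta^1\wedge\zeta^2\;\cH^{n-2}\res\cM.
\]
Here $\cM$ is $(n-2)$-rectifiable, $\zeta^1,\zeta^2$ is an orthonormal basis of its normal plane, and $q$ takes positive integer values. If $L^{-1}\partial_au_\eps\cdot\partial_bu_\eps\rightharpoonup A_{ab}$ as measures, then for $X,Y\in\R^n$ and $\varphi\in C_c(O)$,
\begin{equation}\label{product}
\Big|\int\varphi^2\,dJ(X,Y)\Big|^2\leq\int\varphi^2\,dA(X,X)\int\varphi^2\,dA(Y,Y).
\end{equation}
\end{Lemma}

\begin{Lemma}[{\cite[Theorem 3.8]{AS}}]\label{le-AS}
Let $\nu$ be a finite measure on $\T^N$ whose upper $(N-2)$-density is positive $\nu$-a.e. Let $\Pi$ be a Borel field of symmetric matrices with $\Pi\geq0$ and $\operatorname{tr}\Pi\leq2$. Suppose that $\dv((I-\Pi)\nu)=H\nu$ with $H\in L^1(\nu)$. Then $\nu$ is $(N-2)$-rectifiable, and $\Pi$ is $\nu$-a.e.\ the orthogonal projection onto its normal plane. In particular, $H$ is the generalized mean curvature of $\nu$.
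\end{Lemma}

The density hypothesis holds whenever $\nu$ is concentrated on a set of finite $\cH^{N-2}$ measure.

\subsection{Definition of solutions}

\begin{Definition}
A solution of \eqref{GP} on $[0,T]$ is a function
\[
u\in H^1(0,T;L^2)\cap L^2(0,T;H^2)\cap L^6(\T^N\times(0,T))
\]
that satisfies the equation almost everywhere.
\end{Definition}

\begin{Remark}
Solutions exist for all $N$, all $T$ and all data of finite energy. Indeed, Galerkin approximation gives a weak solution with $u\in L^\infty(0,T;H^1\cap L^4)$ and $\partial_tu\in L^2$. Testing with $\min\{|u|^2,k\}u$ and letting $k\to\infty$ gives $u\in L^6$, and then $\Delta u\in L^2$.
\end{Remark}

Write $e=e(u)$, $j=j(u)$ and $J^\eps_{ab}=\partial_au\times\partial_bu$ for $0\leq a,b\leq N$. In this class the chain rule applies, and in the sense of distributions
\begin{align}
\partial_te-\partial_k(\partial_tu\cdot\partial_ku)&=-|\partial_tu|^2,\label{energy}\\
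\partial_ke-\partial_i(\partial_iu\cdot\partial_ku)&=-\tau(u)\cdot\partial_ku=-\partial_tu\cdot\partial_ku-\beta_\eps J^\eps_{0k},\label{stress}\\
\dv j&=u\times\partial_tu+\tfrac12\beta_\eps\partial_t(|u|^2-1).\label{mass}
\end{align}
We also have
\begin{equation}\label{curl}
\partial_ij_k-\partial_kj_i=2J^\eps_{ik},\qquad \partial_tj_k-\partial_k(u\times\partial_tu)=2J^\eps_{0k}.
\end{equation}
Together with \eqref{mass}, this yields a heat equation for the current:
\begin{equation}\label{heat}
\partial_tj_k-\Delta j_k=2J^\eps_{0k}-2\partial_iJ^\eps_{ik}-\tfrac12\beta_\eps\partial_k\partial_t(|u|^2-1).
\end{equation}
Under the hypotheses of Theorem \ref{thm}, \eqref{energy} gives
\begin{equation}\label{bounds}
\sup_t\int e\leq ML,\qquad \iint|\partial_tu|^2\leq ML,\qquad \iint|\tau(u)|^2\lesssim L^3.
\end{equation}

\section{The motion law}\label{sec:law}

Throughout this section $R=L^{-3}$, and $\rho$ is a standard radial mollifier on $\R^N$ supported in $B(0,R/2)$. We put $\hj=\rho*j(u)$.

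\subsection{Proof of Theorem \ref{thm}}
The main task is to show that the energy not carried by the phase concentrates on a set of codimension two. The argument has three steps.
\begin{enumerate}[(i)]
\item Treat the scales below $R$ at a fixed time, by proving the following.
\begin{Proposition}\label{prop1}
There is $\eta_0>0$ with the following property. Let $u\in H^2\cap L^6(\T^N)$ and $\int e(u)\leq ML$, and let
\[
\cG(u)=\Big\{x:\ R^{2-N}\int_{B(x,5R)}e(u)\leq\eta_0L\Big\}.
\]
Then
\begin{equation}\label{micro}
\int_{\cG(u)}\big(|\nabla u-i\omega\hj\,|^2+W(u)\big)\lesssim L^{-4}\big(1+\|\tau(u)\|_2^2\big).
\end{equation}
\end{Proposition}
\item Treat the scales above $R$ in space-time, where the dispersive term in \eqref{stress} is controlled as a Jacobian.
\item Pass to the limit.
\end{enumerate}

\medskip
\noindent{\bf Step (i):} The first lemma replaces the maximum principle.

\begin{Lemma}\label{le-rep}
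For $u\in H^2\cap L^6(\T^N)$ there is a map $v$ with
\begin{equation}\label{lip}
v\in H^2,\qquad |v|\leq\sqrt2,\qquad |\nabla v|\lesssim\eps^{-1},
\end{equation}
such that
\[
\|\tau(v)\|_2+\eps^{-2}\|u-v\|_2+\eps^{-1}\|\nabla(u-v)\|_2+\eps^{-2}\big\||u|^2-|v|^2\big\|_2\lesssim\|\tau(u)\|_2.
\]
\end{Lemma}

\begin{proof}
Let $f=\eps^{-2}(|u|^2-2)_+u$ and $F(u)=(2-|u|^2)_+u$. Since $f$ is the gradient of a convex function of $u$, approximating $\Delta$ by second differences shows that $-\int\Delta u\cdot f\geq0$. Hence $-\int\tau(u)\cdot f\geq\|f\|_2^2$, and $\|f\|_2\leq\|\tau(u)\|_2$.

The function $F$ is Lipschitz and $|F|\leq\sqrt2$. Therefore $v=(1-\eps^2\Delta)^{-1}F(u)$ satisfies \eqref{lip}. Direct computation gives
\[
(1-\eps^2\Delta)(u-v)=-\eps^2(f+\tau(u)),\qquad \tau(v)=\eps^{-2}(F(v)-F(u)),
\]
and the first three bounds follow. The last one follows from $\big||u|^2-|v|^2\big|\lesssim|u-v|+\eps^2|f|$.
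\end{proof}

In the next three lemmas $v$ satisfies \eqref{lip}, the symbols $e,W,j$ refer to $v$, and $g=|\tau(v)|$. Note that
\begin{equation}\label{Wbound}
(1-|v|^2)^2|\nabla v|^2\lesssim W\lesssim\eps^{-2}.
\end{equation}
Define
\[
E(x,r)=r^{2-N}\!\!\int_{B(x,r)}\!e,\quad P(x,r)=r^{2-N}\!\!\int_{B(x,r)}\!W,\quad G(x,r)=r^{4-N}\!\!\int_{B(x,r)}\!g^2.
\]
The tensor $S=eI-\nabla v\otimes\nabla v$ has trace $(N-2)e+2W$ and divergence $-\tau(v)\cdot\nabla v$. Integrating $\dv_y(S(y-x))$ over $B(x,r)$, and dropping the radial derivative on the boundary, we get
\begin{equation}\label{mono}
r\partial_rE\geq2P-\sqrt{2EG}.
\end{equation}

\begin{Lemma}\label{le-stop}
Let $\eps\leq s\leq\frac14$ and $0<\sigma\leq\Lambda$. Let $X$ be a measurable set on which $E(x,s)\leq\Lambda$. Call $x\in X$ \emph{$(\sigma,s)$-quiet} if $G(x,r)\leq\sigma r/s$ for all $r\in[\eps,s]$. At such points
\[
\sup_{\eps\leq r\leq s}E(x,r)+\int_\eps^sP(x,r)\frac{dr}r\lesssim\Lambda.
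\]
The set $X'$ of the other points of $X$ satisfies
\[
\int_{X'}e\lesssim\frac\Lambda\sigma\,s^2\int_{X+B(0,s)}g^2.
\]
\end{Lemma}

\begin{proof}
By \eqref{mono}, $r\partial_r\sqrt E\geq-\sqrt{G/2}$. Thus $\sqrt E\leq\sqrt\Lambda+\sqrt{2\sigma}$ on every interval $[r_0,s]$ on which $G\leq\sigma r/s$. Inserting this in \eqref{mono} and integrating gives the first claim.

For $x\in X'$ let $r_x$ be the largest $r\in[\eps,s]$ with $G(x,r)\geq\sigma r/s$. Then $E(x,r_x)\lesssim\Lambda$, so that
\[
\int_{B(x,r_x)}e\lesssim\Lambda r_x^{N-2}\leq\frac\Lambda\sigma\,s\,r_x\int_{B(x,r_x)}g^2.
\]
Besicovitch's covering theorem completes the proof.
\end{proof}

\begin{Lemma}\label{le-harm}
Let $\eps\leq r\leq\frac18$ and $B_r=B(x_0,r)$. There is a harmonic vector field $h$ on $B_r$ with
\begin{equation}\label{harm}
r^{2-N}\int_{B_r}|j-h|^2\lesssim\big(1+E(x_0,3r)\big)P(x_0,r)+G(x_0,3r).
\end{equation}
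Furthermore,
\begin{gather}
\int_{B_r}\Big(\big|\nabla|v|^2\big|^2+|v|^2W\Big)\lesssim\int_{B_{2r}}\Big(\big|1-|v|^2\big||\nabla v|^2+\eps^2g^2+\frac{\eps^2}{r^2}W\Big),\label{modulus}\\
|\nabla v-ivj|^2\lesssim W+\big|\nabla|v|^2\big|^2.\label{polar}
\end{gather}
\end{Lemma}

\begin{proof}
Let $\tj=j/\max\{|v|^2,\frac14\}$ and $D_{ik}=\partial_i\tj_k-\partial_k\tj_i$. Then $|\tj|\lesssim|\nabla v|$, and $|\tj-j|^2\lesssim W$ by \eqref{Wbound}. Where $|v|>\frac12$ the field $\tj$ is locally a gradient, so $|D_{ik}|\lesssim|\nabla v|^21_{|v|\leq1/2}\lesssim W$. Let $\psi,\psi_{ik}\in H^1_0(B_r)$ solve
\[
\Delta\psi=\dv\tj,\qquad\Delta\psi_{ik}=D_{ik}.
\]
Then $h_k=\tj_k-\partial_k\psi-\partial_i\psi_{ik}$ is harmonic. Since $\dv\tj=\dv(\tj-j)+v\times\tau(v)$,
\[
\int_{B_r}|\nabla\psi|^2\lesssim\int_{B_r}(W+r^2g^2).
\]

To estimate $\psi_{ik}$, apply Lemma \ref{le-stop} with $X=B_r$, $s=2r$ and $\sigma=\Lambda=2^N(1+E(x_0,3r))$. If $x\in B_r$ is quiet, comparison with the Newtonian potential gives
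\[
|\psi_{ik}(x)|\lesssim\int_{B(x,2r)}\frac{W(y)\,dy}{|x-y|^{N-2}}=P(x,2r)+(N-2)\int_0^{2r}P(x,r')\frac{dr'}{r'}\lesssim\Lambda.
\]
Here we used $P(x,r')\lesssim(r'/\eps)^2$ for $r'\leq\eps$. Hence, for a suitable constant $C_1$, the set $Y=\{|\psi_{ik}|>C_1\Lambda\}$ contains no quiet point.

Let $\bar\psi$ be $\psi_{ik}$ truncated at the heights $\pm C_1\Lambda$. Test the equation for $\psi_{ik}$ first with $\bar\psi$, and then with $\psi_{ik}-\bar\psi$, using the divergence form of $D_{ik}$ the second time. This gives
\[
\int_{B_r\setminus Y}|\nabla\psi_{ik}|^2\lesssim\Lambda\int_{B_r}W,\qquad
\int_Y|\nabla\psi_{ik}|^2\lesssim\int_Y|\tj|^2\lesssim r^2\int_{B_{3r}}g^2,
\]
where the last inequality comes from Lemma \ref{le-stop}. This proves \eqref{harm}.

For \eqref{modulus}, let $\phi$ be a cutoff between $B_r$ and $B_{2r}$. Multiply
\[
\tfrac12\Delta|v|^2+\eps^{-2}(1-|v|^2)|v|^2=|\nabla v|^2+v\cdot\tau(v)
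\]
by $\phi^2(1-|v|^2)$, integrate by parts, and use Young's inequality. Finally, \eqref{polar} follows from \eqref{Wbound} and the identity $\nabla v-ivj=(1-|v|^2)\nabla v+\frac12v\nabla|v|^2$.
\end{proof}

\begin{Lemma}\label{le-eta}
There is $\eta>0$ such that if $E(x,R)\leq\eta L$ and $x$ is $(1,R)$-quiet, then $\big|1-|v(x)|^2\big|\leq\eps^\gamma$.
\end{Lemma}

\begin{proof}
For $\eps\leq r\leq\eps^{1/2}$ we have $G(x,r)\leq\eps^{1/3}$, and $E(x,r)\lesssim\eta L$ by Lemma \ref{le-stop}. Let $\vartheta\leq\frac18$ and $\eps/\vartheta\leq r\leq\eps^{1/2}$. Abbreviate
\[
E=E(x,r),\quad E'=E(x,\vartheta r),\quad P=P(x,r/2),\quad G=G(x,r).
\]
Lemma \ref{le-harm} on $B(x,r/4)$, combined with \eqref{Wbound}, gives
\[
r^{2-N}\int_{B(x,r/4)}\big(|j-h|^2+|\nabla v-ivh|^2+W\big)\lesssim(1+E)P+\sqrt{EP}+G.
\]
As $h$ is harmonic, $\int_{B(x,\vartheta r)}|h|^2\lesssim\vartheta^N\int_{B(x,r/4)}|h|^2$. Consequently
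\[
E'\lesssim\vartheta^2E+\vartheta^{2-N}\big((1+E)P+\sqrt{EP}+G\big).
\]
We fix $\vartheta$ so small that, after Young's inequality,
\begin{equation}\label{decay}
E'\leq\tfrac12E+C(1+E)(P+G).
\end{equation}
Integrating \eqref{mono} over $[\vartheta r,r]$, where the error term is $O(L^{1/2}\eps^{1/6})$, we find
\[
P+G\lesssim E-E'+\eps^{1/7}.
\]
With \eqref{decay} this gives $E\lesssim(1+E)(E-E'+\eps^{1/7})$. In other words,
\begin{equation}\label{step}
E'\leq E-\frac{cE}{1+E}+\eps^{1/7},
\end{equation}
with $c\in(0,1)$ and $\vartheta$ independent of $\eta\leq1$.

Starting from $r=\eps^{1/2}$, we can apply \eqref{step} $n=\lfloor L/(2|\log\vartheta|)\rfloor$ times. While $E\geq1$, each step lowers $E$ by at least $c/3$. If $\eta$ is small, we therefore reach $E\leq1$ within $n/2$ steps. From then on $E'\leq(1-c/2)E+\eps^{1/7}$. It follows that $P(x,\eps)\leq E(x,\eps)\lesssim\eps^\gamma$. On the other hand, $\big|1-|v(x)|^2\big|^{N+2}\lesssim P(x,\eps)$ by \eqref{lip}.
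\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
By \eqref{omega}, $\|\hj\|_2^2\lesssim L$ and $\|\hj\|_\infty\lesssim L^C$. The left side of \eqref{micro} is thus $O(L)$, and we may assume $\|\tau(u)\|_2^2\leq L^5$. Let $v$ be given by Lemma \ref{le-rep}. Then
\begin{multline}\label{close}
\|\nabla(u-v)\|_2+\big\|W(u)^{1/2}-W(v)^{1/2}\big\|_2\\
+\|v-\omega\|_2+\|\rho*j(v)-\hj\|_\infty\leq\eps^\gamma.
\end{multline}

Fix $x_0\in\cG(u)$ and write $B_r=B(x_0,r)$. Below, $e,W,j$ refer to $v$. If $\eta_0=\eta/2$, then $E(x,R)\leq\eta L$ on $B_{4R}$. By Lemma \ref{le-stop}, the points of $B_{4R}$ that are not $(1,R)$-quiet carry energy at most $CLR^2\int_{B_{5R}}g^2$. At the other points Lemma \ref{le-eta} applies. Therefore \eqref{modulus} yields
\[
\int_{B_{2R}}\Big(\big|\nabla|v|^2\big|^2+W\Big)\lesssim\int_{B_{5R}}\big(\eps^\gamma e+LR^2g^2\big).
\]
Inserting this in \eqref{harm} with $r=R$, we obtain
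\[
\int_{B_R}|j-h|^2\lesssim\int_{B_{5R}}\big(\eps^\gamma e+L^2R^2g^2\big).
\]
Since $\rho*h=h$ on $B_{R/2}$, the same bound holds for $\int_{B_{R/2}}|j-\rho*j|^2$. By \eqref{polar}, it also holds for $\int_{B_{R/2}}(|\nabla v-iv\,\rho*j|^2+W)$.

Cover $\cG(u)$ by such balls $B_{R/2}$ so that the balls $B_{5R}$ have bounded overlap. Summing, and using $L^2R^2=L^{-4}$, Lemma \ref{le-rep} and \eqref{close}, we arrive at \eqref{micro}.
\end{proof}

\medskip
\noindent{\bf Step (ii):} We return to the solutions $u=u_\eps$. Let
\[
\mu_\eps=L^{-1}e\,dx\,dt,\qquad \delta_\eps=L^{-1}|\partial_tu|^2\,dx\,dt,
\]
which have bounded mass, and let
\[
\cE(z,r)=r^{-N}\mu_\eps(Q(z,r)),\qquad \cD(z,r)=r^{2-N}\delta_\eps(Q(z,r)).
\]
All cylinders below have radius at most $\frac12$ and closure in $\T^N\times(0,T)$.

We first record a scaled form of Lemma \ref{le-JS}. Let $r\geq L^{-3N}$ and $L^{-3N}\leq\lambda\leq1$. If $\varphi$ is Lipschitz, vanishes outside $Q(z,r)$, and satisfies $|\varphi|+r|\nabla\varphi|+r^2|\partial_t\varphi|\lesssim1$, then
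\begin{equation}\label{jac}
\begin{split}
r^{-N}\Big|\iint\varphi J^\eps_{ik}\Big|&\lesssim\cE(z,r)+\eps^\gamma,\\
r^{1-N}\Big|\iint\varphi J^\eps_{0k}\Big|&\lesssim\lambda\cE(z,r)+\lambda^{-1}\cD(z,r)+\eps^\gamma.
\end{split}
\end{equation}
For the first bound, apply Lemma \ref{le-JS} in the variables $(x_i,x_k)$ and integrate in the others. For the second, do the same in $(\lambda t/r,x_k)$. In both cases the error is $\eps^\gamma$ times a power of $L$.

Pass to a subsequence along which $\mu_\eps\rightharpoonup\mu$, the conclusions of Lemma \ref{le-comp} hold in space-time, and $L^{-1/2}\omega\times\nabla u\rightharpoonup w$ in $L^2$. By \eqref{omega}, $L^{-1/2}j\to w$ in distributions. The Jacobians converge in distributions, and $\beta_\eps(|u|^2-1)\to0$ in $L^2$. Dividing \eqref{mass}--\eqref{heat} by $L^{1/2}$, we conclude that $w$ is curl free, that $\partial_tw=\Delta w$, and that
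\begin{equation}\label{w0}
L^{-1/2}\,\omega\times\partial_tu\rightharpoonup\dv w\quad\text{in }L^2.
\end{equation}

\begin{Proposition}\label{prop2}
There is $\sigma\in(0,1)$ with the following property. Let $0<\ell\leq\frac1{12}$, and let $U\subset\T^N\times(36\ell^2,T-36\ell^2)$ be open. If $\cE(z,5\ell)\leq\sigma$ for all $z\in U$ and all small $\eps$, then
\[
\mu(U)\leq\frac12\iint_U|w|^2+C\ell^2,
\]
where $C$ does not depend on $\ell$ or $U$.
\end{Proposition}

\begin{proof}
Let $\chi$ be smooth, even and nonincreasing on $[0,\infty)$, with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Choose $r_*=2^{-n}\ell\in[L^{-3N},2L^{-3N})$, so that $n\lesssim\log L$.

\smallskip
\emph{Almost monotonicity.} Fix $z\in U$, move it to the origin, and set
\[
Y(t,r)=\frac{r^{2-N}}L\int\chi(|x|/r)\,e\,dx,\qquad \Phi(r)=\int r^{-2}\chi(t/r^2)\,Y(t,r)\,dt.
\]
Then $\cE(z,r/2)\lesssim\Phi(r)\leq\cE(z,r)$. By \eqref{energy},
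\begin{equation}\label{Yt}
\int_{|t|<r^2}|\partial_tY|\,dt\lesssim\cD+\sqrt{\cE\cD},
\end{equation}
with $\cE,\cD$ evaluated at $(z,r)$. Testing \eqref{stress} with $\chi(|x|/r)x$ and dropping nonnegative terms as in \eqref{mono}, we get
\[
r\partial_rY\geq-\frac{r^{2-N}}L\int\chi(|x|/r)\,x_k\big(\partial_tu\cdot\partial_ku+\beta_\eps J^\eps_{0k}\big)\,dx.
\]
Moreover, $r\partial_r[r^{-2}\chi(t/r^2)]=-2\partial_t[(t/r^2)\chi(t/r^2)]$. Since $|\beta_\eps|\lesssim L$, it follows from \eqref{jac} and \eqref{Yt} that
\begin{equation}\label{mono2}
r\Phi'(r)\geq-C\big(\lambda\cE+\lambda^{-1}\cD+\eps^\gamma\big),\qquad r_*\leq r\leq\ell,\quad L^{-3N}\leq\lambda\leq1.
\end{equation}

Suppose that $\cD(z,r)\leq\sigma r/\ell$ for $r\in(r_0,\ell]$, where $r_*\leq r_0\leq\ell$. Take $\lambda=c(r/\ell)^{1/2}$ in \eqref{mono2} and integrate. For $m=\sup_{r_0\leq r\leq5\ell}\cE(z,r)$ this gives $m\lesssim\sigma+cm+\sigma/c+\eps^\gamma$. Fixing a small $c$, we obtain
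\begin{equation}\label{small}
\cE(z,r)\lesssim\sigma\qquad\text{for }r_0\leq r\leq5\ell.
\end{equation}

\smallskip
\emph{The discarded set.} Let $\cT$ be the set of $z\in U$ such that $\cD(z,r)\leq\sigma r/\ell$ for all $r\in[r_*,\ell]$. For $z\in U\setminus\cT$, let $r_z$ be the largest $r\in[r_*,\ell]$ with $\cD(z,r)\geq\sigma r/\ell$. By \eqref{small},
\[
\mu_\eps(Q(z,5r_z))\lesssim\sigma r_z^N\leq\ell\,r_z\,\delta_\eps(Q(z,r_z)).
\]
Vitali's lemma then gives
\begin{equation}\label{discard}
\mu_\eps(U\setminus\cT)\lesssim\ell^2.
\end{equation}

\smallskip
\emph{The scales below $R$.} Let $z\in\cT$. By \eqref{small} and \eqref{Yt}, $Y(t,12R)\lesssim\sigma$ for all $|t|\leq R^2$. We now fix $\sigma$ so small that this implies
\begin{equation}\label{inG}
Q(z,R)\subset\cG:=\{(x,t):x\in\cG(u(t))\}.
\end{equation}
Proposition \ref{prop1} and \eqref{bounds} give
\begin{equation}\label{onG}
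\iint_{\cG}\big(|\nabla u-i\omega\hj\,|^2+W\big)\lesssim L^{-1}.
\end{equation}

\smallskip
\emph{The sum over dyadic scales.} Let $\Gamma$ be the heat kernel, extended by zero to $t\leq0$, and let $\chi_r=\chi(|x|/r)\chi(t/r^2)$. Define
\[
K_r=(\partial_t-\Delta)\big((1-\chi_r)\Gamma\big),\qquad \Psi_r=(\chi_r-\chi_{r/2})\Gamma.
\]
Both kernels are smooth and vanish outside $Q(0,r)$. They are obtained from $K_1$ and $\Psi_1$ by parabolic dilation, with factors $r^{-N-2}$ and $r^{-N}$ respectively. Since $K_r=\delta_0-(\partial_t-\Delta)(\chi_r\Gamma)$, with $\delta_0$ the Dirac mass, we have
\[
\iint K_r=1,\qquad K_r*w=w,\qquad K_{r/2}-K_r=(\partial_t-\Delta)\Psi_r.
\]
For $r_*\leq r\leq\ell$, equations \eqref{heat} and \eqref{jac} with $\lambda=1$ yield
\[
|(K_{r/2}-K_r)*j(z)|\lesssim r^{-1}\big(\cE(z,r)+\cD(z,r)\big)+\eps^\gamma.
\]
On $\cT$ we have $\cE+\cD\lesssim1$, while $\int_Ur^{-2}(\cE+\cD)\,dz\lesssim1$ by Fubini's theorem. Each dyadic block therefore has $L^2(\cT)$ norm $O(1)$, and
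\begin{equation}\label{shells}
\|K_{r_*}*j-K_\ell*j\|_{L^2(\cT)}\lesssim n\lesssim\log L.
\end{equation}

It remains to compare $K_{r_*}*j$ with $\hj$. By \eqref{curl} and \eqref{bounds}, the first derivatives of $\hj$ in space and time have $L^2$ norm at most $CLR^{-N/2-1}\lesssim L^{3N}$. Hence $\|K_{r_*}*\hj-\hj\|_{L^2(U)}\lesssim1$. Next,
\[
j-\hj=\omega\times(\nabla u-i\omega\hj\,)+(u-\omega)\times\nabla u,
\]
so \eqref{omega}, \eqref{inG} and \eqref{onG} give $\|K_{r_*}*(j-\hj)\|_{L^2(\cT)}\lesssim1$. Finally, $L^{-1/2}K_\ell*j\to K_\ell*w=w$ uniformly on $U$.

Combining these facts with \eqref{shells}, we see that $\|L^{-1/2}\hj-w\|_{L^2(\cT)}\to0$. By \eqref{onG}, $\limsup\mu_\eps(\cT)\leq\frac12\iint_U|w|^2$. Since $U$ is open, the proposition follows from \eqref{discard}.
\end{proof}

\medskip
\noindent{\bf Step (iii):} Let $A$ and $J$ be the space-time measures of Lemma \ref{le-comp}, and let $\mathbf w=(\dv w,w)$. By \eqref{w0} and weak lower semicontinuity, the matrix measure
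\[
B=A-\mathbf w\otimes\mathbf w\,dx\,dt
\]
is positive semidefinite. Set $\nu=\mu-\frac12|w|^2\,dx\,dt$. Then $2\nu\geq B_{kk}\geq0$, and $\nu=\nu_t\,dt$ by \eqref{bounds}. By the positivity of $B$ we may write
\[
B_{ik}=\Pi_{ik}\,\nu,\qquad B_{0k}=-V_k\,\nu,\qquad \Pi\geq0,\quad\operatorname{tr}\Pi\leq2,\quad V\in L^1(\nu).
\]

\smallskip
\emph{Concentration.} Let
\[
\Sigma=\Big\{z:\ \limsup_{r\to0}r^{-N}\mu(Q(z,r))\geq2^{-N}\sigma\Big\}.
\]
We claim that $\nu$ is concentrated on $\Sigma$. By inner regularity, it suffices to prove $\nu(Z)=0$ for each compact set $Z$ on which $\mu(Q(z,r))\leq2^{-N}\sigma r^N$ for all $r$ below a fixed radius.

Let $\ell$ be small. For $z\in Z$,
\[
\limsup_{\eps\to0}\mu_\eps\big(Q(z,\tfrac{11}2\ell)\big)\leq\mu(Q(z,6\ell))<\sigma(5\ell)^N.
\]
Finitely many cylinders $Q(z,\ell/2)$ cover $Z$. Hence Proposition \ref{prop2} applies to every sufficiently small neighborhood of $Z$, and $\nu(Z)\lesssim\ell^2$. Letting $\ell\to0$ proves the claim.

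By Vitali's lemma, $\Sigma$ can be covered by cylinders $Q((x_a,t_a),r_a)$ with arbitrarily small radii and $\sum_ar_a^N\lesssim1$. For such a covering,
\[
\int\sum_{a:\,|t-t_a|<r_a^2}r_a^{N-2}\,dt\lesssim1.
\]
By Fatou's lemma, almost every time slice of $\Sigma$ has finite $\cH^{N-2}$ measure.

\smallskip
\emph{The limit equations.} Since $w$ is curl free and solves the heat equation,
\[
\partial_t\tfrac12|w|^2-\dv(w\dv w)=-(\dv w)^2,\qquad \partial_k\tfrac12|w|^2-\partial_i(w_iw_k)=-w_k\dv w.
\]
Divide \eqref{energy} and \eqref{stress} by $L$, let $\eps\to0$, and subtract these identities. The result is
\begin{align}
\partial_t\nu+\dv(V\nu)&=-B_{00},\label{lim1}\\
\partial_i\big((I-\Pi)_{ik}\,\nu\big)&=V_k\,\nu-\beta J_{0k}.\label{lim2}
\end{align}
By approximation, \eqref{product} holds with $\varphi^2$ replaced by the indicator function of a Borel set. As $J$ is carried by the Lebesgue null set $\cM$, we may then replace $A$ by $B$. Each nonzero entry of $J$ has a spatial index. Therefore $J=\Omega\nu$ with $\Omega\in L^1(\nu)$, and
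\begin{equation}\label{Om}
|\Omega(X,Y)|^2\leq\Pi(X,X)\,\Pi(Y,Y)\quad\nu\text{-a.e., for all }X,Y\in\R^N.
\end{equation}

Now \eqref{lim2} and Lemma \ref{le-AS} apply at a.e.\ time. They show that $\nu_t=\theta\,\cH^{N-2}\res\Sigma_t$ for a rectifiable subset $\Sigma_t$ of the slice of $\Sigma$, that $\Pi$ is the normal projection, and that
\begin{equation}\label{H}
H_k=V_k-\beta\,\Omega_{0k}.
\end{equation}
Because $\Pi$ is a projection, the positivity of $B$ implies that $V$ is normal and that
\begin{equation}\label{B00}
B_{00}\geq|V|^2\nu.
\end{equation}
In particular $V\in L^2(\nu)$.

By \eqref{Om}, the spatial part of $\Omega$ equals $\alpha\,\xi^1\wedge\xi^2$, with $0\leq\alpha\leq1$ and $\xi^1,\xi^2$ an orthonormal basis of the normal plane. The spatial part of the form $\zeta^1\wedge\zeta^2$ in Lemma \ref{le-comp} has the same norm as the tangential gradient of $t$ on $\cM$. The coarea formula thus gives $\alpha\theta=\pi q$, where $q$ is extended by zero off $\cM$. This proves (a) and (c).

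\smallskip
\emph{The Jacobian moves with velocity $V$.} Let $m=\cH^{N-1}\res\cM$. Since $m\ll\nu$, the Lebesgue decomposition $\nu=fm+\nu^s$ has $f>0$ $m$-a.e. At $m$-a.e.\ point $z_0$ the following hold: $\cM$ has an approximate tangent plane $T_0$; the point is a Lebesgue point of $f$ and $fV$; the measure $(1+|V|)\nu^s$ has density zero with respect to $m$; and $B_{00}$ has finite density with respect to $m$.

Test \eqref{lim1} with $r^{2-N}\varphi((z-z_0)/r)$, using the Euclidean dilation of space-time, and let $r\to0$. We obtain
\[
\int_{T_0}\big(\partial_t\varphi+V(z_0)\cdot\nabla\varphi\big)\,d\cH^{N-1}=0\qquad\text{for all }\varphi\in C_c^\infty(\R^{N+1}).
\]
Hence $(1,V(z_0))\in T_0$. The form $\Omega$ annihilates $T_0$, and it vanishes $\nu$-a.e.\ off $\cM$. Consequently
\begin{equation}\label{Om0}
\Omega_{0k}=-V_i\,\Omega_{ik}=-\frac{\pi q}\theta\,V^\perp_k\qquad\nu\text{-a.e.}
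\end{equation}

Equations \eqref{H} and \eqref{Om0} give \eqref{law}. In particular $H\in L^2(\nu)$, which completes (b), and $V\cdot H=|V|^2$. Inequality \eqref{brakke} now follows from \eqref{lim1} and \eqref{B00}. Finally, \eqref{curl} implies $\partial_tJ_{ik}=\partial_iJ_{0k}-\partial_kJ_{0i}$, and by \eqref{Om0} this is the transport equation in (d). Theorem \ref{thm} is proved. \qed

\subsection{Explicit forms of the law}
We now prove Theorem \ref{thm2}. Statement (1) is \eqref{law} with $\beta=0$.

Rotating $V+bV^\perp=H$ gives $V^\perp-bV=H^\perp$, so that $(1+b^2)V=H-bH^\perp$. Since $|b|\leq|\beta|$,
\[
V\cdot H=\frac{|H|^2}{1+b^2}\geq\frac{|H|^2}{1+\beta^2}.
\]
Taking in \eqref{brakke} functions of time that approximate $1_{(t_1,t_2)}$, we obtain (2).

In the setting of (3) we have $b=\beta$, $H=\kappa\mathbf n$ and $H^\perp=\kappa\mathbf b$, so (3) follows from (2). \qed

\begin{thebibliography}{99}

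\bibitem{ABO} G. Alberti, S. Baldo, and G. Orlandi, \emph{Variational convergence for functionals of Ginzburg--Landau type}, Indiana Univ. Math. J. 54 (2005), 1411--1472.

\bibitem{AS} L. Ambrosio and H. M. Soner, \emph{A measure theoretic approach to higher codimension mean curvature flows}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 25 (1997), 27--49.

\bibitem{BBO} F. Bethuel, H. Brezis, and G. Orlandi, \emph{Asymptotics for the Ginzburg--Landau equation in arbitrary dimensions}, J. Funct. Anal. 186 (2001), 432--520.

\bibitem{BOS} F. Bethuel, G. Orlandi, and D. Smets, \emph{Convergence of the parabolic Ginzburg--Landau equation to motion by mean curvature}, Ann. of Math. 163 (2006), 37--163.

\bibitem{Bra} K. Brakke, \emph{The Motion of a Surface by Its Mean Curvature}, Princeton University Press, 1978.

\bibitem{CD} A. Cheskidov and M. Dai, \emph{Regularity criteria for the 3D Navier--Stokes and MHD equations}, arXiv:1507.06611.

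\bibitem{CS} A. Cheskidov and R. Shvydkoy, \emph{A unified approach to regularity problems for the 3D Navier--Stokes and Euler equations: the use of Kolmogorov's dissipation range}, J. Math. Fluid Mech. 16 (2014), 263--273.

\bibitem{Jer} R. L. Jerrard, \emph{Vortex filament dynamics for Gross--Pitaevsky type equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 1 (2002), 733--768.

\bibitem{JS99} R. L. Jerrard and H. M. Soner, \emph{Scaling limits and regularity results for a class of Ginzburg--Landau systems}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999), 423--466.

\bibitem{JS} R. L. Jerrard and H. M. Soner, \emph{The Jacobian and the Ginzburg--Landau energy}, Calc. Var. Partial Differential Equations 14 (2002), 151--191.

\bibitem{KMMS} M. Kurzke, C. Melcher, R. Moser, and D. Spirn, \emph{Dynamics for Ginzburg--Landau vortices under a mixed flow}, Indiana Univ. Math. J. 58 (2009), 2597--2621.

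\bibitem{Lin} F.-H. Lin, \emph{Complex Ginzburg--Landau equations and dynamics of vortices, filaments, and codimension-2 submanifolds}, Comm. Pure Appl. Math. 51 (1998), 385--441.

\bibitem{LR} F.-H. Lin and T. Rivi\`ere, \emph{A quantization property for moving line vortices}, Comm. Pure Appl. Math. 54 (2001), 826--850.

\bibitem{Mel} C. Melcher, \emph{Existence of partially regular solutions for Landau--Lifshitz equations in $\R^3$}, Comm. Partial Differential Equations 30 (2005), 567--587.

\bibitem{Mio} E. Miot, \emph{Dynamics of vortices for the complex Ginzburg--Landau equation}, Anal. PDE 2 (2009), 159--186.

\bibitem{MR} L. Mugnai and M. R\"oger, \emph{The Allen--Cahn action functional in higher dimensions}, Interfaces Free Bound. 10 (2008), 45--78.

\bibitem{Riv} T. Rivi\`ere, \emph{Line vortices in the $U(1)$-Higgs model}, ESAIM Control Optim. Calc. Var. 1 (1996), 77--167.

\bibitem{SS} E. Sandier and S. Serfaty, \emph{A product-estimate for Ginzburg--Landau and corollaries}, J. Funct. Anal. 211 (2004), 219--244.

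\bibitem{Sch} K. W. Schwarz, \emph{Three-dimensional vortex dynamics in superfluid $^4$He: line-line and line-boundary interactions}, Phys. Rev. B 31 (1985), 5782--5804.

\bibitem{W04} C. Wang, \emph{On moving Ginzburg--Landau vortices}, Comm. Anal. Geom. 12 (2004), 1185--1199.

\bibitem{W06} C. Wang, \emph{On Landau--Lifshitz equation in dimensions at most four}, Indiana Univ. Math. J. 55 (2006), 1615--1644.

\end{thebibliography}

\end{document}
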